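\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\ms}{\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\sm}{\setminus}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Harmonic measure in higher codimension]{Harmonic measure in higher codimension: the Euclidean distance and the converse problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
Let $\Gamma\subset\R^n$ be Ahlfors regular of dimension $d<n-1$. We show that the harmonic measure of $-\dv \dist(\cdot,\Gamma)^{d+1-n}\nabla$ is an $A_\infty$ weight on every uniformly rectifiable $\Gamma$ when $d\le4$. The range is sharp: when $d\ge5$, this measure is singular on the generic $C^1$ graph. We also disprove the conjecture of David and Mayboroda that, for the regularized distances and outside of one special exponent, the $A_\infty$ property implies uniform rectifiability. The implication fails for every $d<n-1$ and every exponent.

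\ms\noindent{\bf R\'esum\'e en Fran\c cais.}
Soit $\Gamma\subset\R^n$ Ahlfors-r\'egulier de dimension $d<n-1$. Pour $d\le 4$, la mesure harmonique de $-\dv \dist(\cdot,\Gamma)^{d+1-n}\nabla$ est un poids $A_\infty$ d\`es que $\Gamma$ est uniform\'ement rectifiable. Pour $d\ge5$, elle est singuli\`ere sur un graphe $C^1$ g\'en\'erique. Enfin, pour tout $d<n-1$ et tout exposant dans la distance r\'egularis\'ee, la propri\'et\'e $A_\infty$ n'entra\^ine pas la rectifiabilit\'e.

\ms\noindent{\bf Key words/Mots cl\'es.}
Degenerate elliptic operators, uniform rectifiability, singular harmonic measure, Borsuk--Ulam theorem / Op\'erateurs elliptiques d\'eg\'en\'er\'es, rectifiabilit\'e uniforme, mesure harmonique singuli\`ere, th\'eor\`eme de Borsuk--Ulam.

\tableofcontents

\section{Introduction}

For boundaries of codimension one, the link between harmonic measure and rectifiability is now well understood. Absolute continuity with respect to surface measure was obtained by F. and M. Riesz for rectifiable Jordan curves \cite{RR}, by Dahlberg for Lipschitz graphs \cite{Dah}, and by David, Jerison, and Semmes for chord-arc domains \cite{DJ}, \cite{Se}. In the other direction, absolute continuity forces rectifiability \cite{AHM3TV}, and its quantitative form amounts to uniform rectifiability together with a connectedness condition \cite{AHMMT}.

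In \cite{DFM0}, David, Feneuil, and Mayboroda began a parallel theory for closed sets $\Gamma\subset\R^n$ that are Ahlfors regular of dimension $0<d<n-1$. Such a set is the support of an Ahlfors regular measure, that is, a measure $\mu$ with
\begin{equation}\label{AR}
C_0^{-1}r^d\le\mu(B(x,r))\le C_0r^d\quad\text{for }x\in\Gamma\text{ and }r>0,
\end{equation}
and $\sigma=\H^d|_\Gamma$ is one of these measures. On $\Omega=\R^n\sm\Gamma$, the Laplacian is replaced by
\begin{equation}\label{Lalpha}
L_{\alpha,\mu}=-\dv D_{\alpha,\mu}^{d+1-n}\nabla,\qquad
D_{\alpha,\mu}(X)=\Big(\int_\Gamma|X-y|^{-d-\alpha}d\mu(y)\Big)^{-1/\alpha},
\end{equation}
with $\alpha>0$. The function $D_{\alpha,\mu}$ is smooth and comparable to $\delta=\dist(\cdot,\Gamma)$. We also allow $\alpha=\infty$, with $D_{\infty,\mu}=\delta$, and then write
\[
L_\infty=-\dv\delta^{d+1-n}\nabla .
\]
Each of these operators has harmonic measures $\omega^X$, $X\in\Omega$. Each ball $B=B(x,r)$ centered on $\Gamma$ contains a corkscrew point $X_B$, with $\delta(X_B)\ge r/C$. We write $\omega\in A_\infty(\sigma)$ if for each $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all such balls and all Borel sets $E\subset \Gamma\cap B$, the inequality $\omega^{X_B}(E)<\varepsilon'\omega^{X_B}(B)$ implies $\sigma(E)<\varepsilon\sigma(B)$.

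The main theorem of \cite{DFM0}, proved in detail in \cite{DFM2}, gives $\omega\in A_\infty(\sigma)$ when $\alpha<\infty$ and $\Gamma$ is a Lipschitz graph with small constant. David and Mayboroda \cite{DM} and Feneuil \cite{Fe} extended it to all uniformly rectifiable sets, that is, Ahlfors regular sets of integer dimension $d$ with big pieces of Lipschitz images of $\R^d$. Our purpose is to settle two questions that these works leave open.

The first one concerns the simplest operator of the family, $L_\infty$. The theorem of \cite{DFM0} covers it when $d=1$, and the authors ask whether $\delta$ is smooth enough when $d\ge2$. As far as we know this has remained open, even for small Lipschitz graphs; see the discussion in the introduction of \cite{DM}. The answer depends on the dimension.

\begin{theorem}\label{T1}
Let $d\in\{1,2,3,4\}$, $n\ge d+2$, and let $\Gamma\subset\R^n$ be uniformly rectifiable of dimension $d$. Then the harmonic measure of $L_\infty$ lies in $A_\infty(\sigma)$, with constants that depend only on $n$ and the regularity and uniform rectifiability constants of $\Gamma$.
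\end{theorem}

Let $C^1_0$ be the Banach space of $C^1$ maps $f:\R^d\to\R^{n-d}$ such that $f$ and $\nabla f$ tend to $0$ at infinity.

\begin{theorem}\label{T2}
Let $d\ge5$ and $n\ge d+2$. For every $f$ in a dense $G_\delta$ subset of $C^1_0$, the harmonic measure of $L_\infty$ on the graph of $f$ is singular with respect to $\sigma$. In particular, this happens on $C^1$ graphs with arbitrarily small Lipschitz constant.
\end{theorem}

Here is where the threshold comes from. Put bumps of height and width about $h$ on a $d$-plane, at mutual distances $\sqrt h$. They cover a proportion $h^{d/2}$ of the plane, and this is what they cost in terms of uniform rectifiability. Yet they change $\delta$ by about $h$ on a region of unit size, and this counts as $h^2$ in the Carleson conditions that govern harmonic measure. The two exponents agree when $d=4$. To include this endpoint we shall measure the oscillations of $\delta$ with $L^1$ averages on Whitney balls, in place of the usual $L^2$ averages or suprema.

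The second question is the converse. David, Engelstein, and Mayboroda \cite{DEM} found that if $d<n-2$ and $\alpha=n-d-2$, then $D_{\alpha,\mu}$ is itself a solution, and $\omega\in A_\infty(\sigma)$ on every Ahlfors regular set. It is conjectured in the introduction of \cite{DM} that this exponent is the only exception, so that for all other $\alpha$ the $A_\infty$ property would imply uniform rectifiability. We show that there is no $\alpha$ for which it does.

\begin{theorem}\label{T3}
Let $0<d<n-1$ and $0<\alpha\le\infty$. There is an Ahlfors regular set $\Gamma\subset\R^n$ of dimension $d$, purely unrectifiable if $d$ is an integer, with the following properties.

(i) For one Ahlfors regular measure $\mu$ on $\Gamma$, the harmonic measure of $L_{\alpha,\mu}$ with pole at infinity is a constant multiple of $\mu$.

(ii) For every Ahlfors regular measure $\mu'$ on $\Gamma$, including $\sigma$, the harmonic measure of $L_{\alpha,\mu'}$ lies in $A_\infty(\sigma)$.
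\end{theorem}

The set that we construct depends on $\alpha$. The closest earlier examples concern the Laplacian. They are planar Cantor sets without dimension drop for harmonic measure, built by David, Jeznach, and Julia in small dimensions \cite{DJJ}, and by Cai, Jeznach, and Tolsa in all dimensions less than $1$ \cite{CJT1}, \cite{CJT2}. We take from them the idea of adjusting each piece of a Cantor set separately. Their proofs use estimates on the logarithmic potential, for which we have no substitute here. We rotate the pieces instead, and find the right angles with Gromov's version of the Borsuk--Ulam theorem \cite{Gr}, \cite{Me}.

\section{Proofs of the main results}

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ when $A\lesssim B\lesssim A$. For $X\in\Omega$ we set $B_X=B(X,\delta(X)/4)$. We say that $f\in CM$ if $\int_{B(x,r)}|f|^2\delta^{d-n}\lesssim r^d$ for $x\in\Gamma$ and $r>0$. We say that $f\in CM_1$ if $f^\flat\in CM$, where $f^\flat(X)=\fint_{B_X}|f|$. By Cauchy--Schwarz and Fubini, $CM\subset CM_1$. We shall often use the following consequence of \eqref{AR}:
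\begin{equation}\label{layer}
\int_{B(x,r)\cap\{\delta<\rho\}}\delta^{d+1-n}\lesssim\rho\, r^d\quad\text{for }x\in\Gamma\text{ and }r,\rho>0.
\end{equation}

\subsection{Elliptic theory}

Let $L=-\dv a\nabla$, where $a\approx\delta^{d+1-n}$ is scalar. We quote three facts.

First, solutions satisfy the Harnack inequality, and the Caccioppoli and H\"older estimates inside $\Omega$ and at the boundary. A nonnegative solution that vanishes on $\Gamma$ is bounded, on each ball $B$ centered on $\Gamma$, by $C$ times its value at $X_B$. See \cite{DFM1}.

Second, up to a constant factor there is a unique positive solution $G$ with zero trace on $\Gamma$ such that $a|\nabla G|^2\in L^1_{loc}(\R^n)$. This is the Green function with pole at infinity. The harmonic measure with pole at infinity is defined by
\begin{equation}\label{riesz}
\int_\Gamma\varphi\,d\omega^\infty=-\int_\Omega a\nabla G\cdot\nabla\varphi
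\end{equation}
for Lipschitz $\varphi$ with compact support in $\R^n$. It is doubling, and for $B=B(x,r)$ centered on $\Gamma$ and $E\subset\Gamma\cap B$,
\begin{equation}\label{cfms}
\omega^\infty(B)\approx r^{d-1}G(X_B),\qquad \omega^{X_B}(E)\approx\omega^\infty(E)/\omega^\infty(B).
\end{equation}
See \cite[Section 6]{DEM} and \cite[Lemma 3.2]{DaFM}. These objects are normalized limits of their analogues with finite poles, for which \eqref{cfms} is proved in \cite[Chapter 11]{DFM1}. In particular $\omega^\infty$ has the same null sets as each $\omega^X$.

Third, $\omega\in A_\infty(\sigma)$ as soon as $\delta\nabla u\in CM$, with a uniform constant, for all solutions $u$ with $0\le u\le1$. This criterion comes from \cite{KKiPT}; for our setting see \cite[Section 1.3]{Fe} and \cite{FP}.

We start with a routine compactness lemma, of the kind used in \cite{DM2}.

\begin{lemma}\label{stab}
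Let $\Gamma_k$ and $\Gamma$ be Ahlfors regular, with distance functions $\delta_k$ and $\delta$. Let $a_k\approx\delta_k^{d+1-n}$, and suppose that all constants are uniform in $k$. Assume that $\delta_k\to\delta$ locally uniformly in $\R^n$ and $a_k\to a$ locally uniformly in $\Omega$. Normalize the Green functions by $G_k(X_0)=G(X_0)=1$ for some $X_0\in\Omega$. Then $\omega_k^\infty\to\omega^\infty$ weakly.
\end{lemma}

\begin{proof}
On each ball of $\R^n$, the $G_k$ are uniformly bounded, uniformly H\"older, and of uniformly bounded energy. So every subsequence has a further subsequence that converges locally uniformly in $\R^n$ and weakly in $W^{1,2}_{loc}(\Omega)$. The limit is a nonnegative solution of locally finite energy, vanishes on $\Gamma$, and equals $1$ at $X_0$. Hence it is $G$. We can now pass to the limit in \eqref{riesz} on the set $\{\delta\ge\rho\}$. For $k$ large, $\{\delta<\rho\}\subset\{\delta_k<2\rho\}$ contributes $O(\rho^{1/2})$, by Cauchy--Schwarz and \eqref{layer}.
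\end{proof}

The next lemma is a variant of Feneuil's integration by parts \cite{Fe}, which goes back to \cite{KP}. The difference is that, for Lipschitz coefficients, $CM_1$ can replace $CM$.

\begin{lemma}\label{crit}
Suppose that $a$ is locally Lipschitz, with $\delta|\nabla a|\lesssim a$. Suppose that there are a locally Lipschitz function $g\approx\delta$ and a divergence free vector field $J$ on $\Omega$ such that $|J|\lesssim a$ and
\[
V:=\nabla g-a^{-1}J\in CM_1 .
\]
Then $\omega\in A_\infty(\sigma)$.
\end{lemma}

\begin{proof}
Let $Lu=0$, with $0\le u\le1$, and let $B=B(x,r)$ be centered on $\Gamma$. Take a standard cut-off $\chi$, equal to $1$ on $B$ and supported in $2B$. For $\varepsilon<r$, set $\varphi=\chi\min(1,(\delta/\varepsilon-1)_+)$. It is enough to bound $I=\int ag\varphi^2|\nabla u|^2$, which is finite, by $Cr^d$. The function $S(X)=\sup_{2B_X}|\nabla\varphi|$ is supported in $4B$ and is at most $Cr^{-1}+C\varepsilon^{-1}\one_{\{\delta\le4\varepsilon\}}$. Thus \eqref{layer} gives
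\begin{equation}\label{cut}
\int a\,(S+\delta S^2)\lesssim r^d .
\end{equation}
We test the equation against $ug\varphi^2$ and use $\int J\cdot\nabla(u^2\varphi^2)=0$ to get
\[
I=\int u^2\varphi\,J\cdot\nabla\varphi-2\int agu\varphi\,\nabla u\cdot\nabla\varphi-\int au\varphi^2\,\nabla u\cdot V .
\]
By \eqref{cut}, the first two terms are $O(r^d+r^{d/2}I^{1/2})$. For the last one, the interior gradient estimates for Lipschitz coefficients give $|\nabla u|\lesssim\delta^{-1}$ and $\sup_{B_X}|\nabla u|^2\lesssim\fint_{2B_X}|\nabla u|^2$. Since $\varphi$ oscillates by at most $\delta(X)S(X)$ on $2B_X$,
\[
U(X):=\sup_{B_X}\varphi|\nabla u|\lesssim\Big(\fint_{2B_X}\varphi^2|\nabla u|^2\Big)^{1/2}+S(X).
\]
By Fubini, Cauchy--Schwarz, and \eqref{cut}, the last term is therefore at most
\[
C\int_{4B}\delta^{d+1-n}UV^\flat\lesssim r^{d/2}\Big(\int\delta^{d+2-n}U^2\Big)^{1/2}\lesssim r^{d/2}(I+r^d)^{1/2}.
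\]
Hence $I\lesssim r^d$.
\end{proof}

\subsection{Absolute continuity when $d\le4$}

We now prove Theorem \ref{T1}. In this subsection the scales $r$ and $s$ run over $2^\Z$. We begin with a covering lemma, which is the only place where we need $d\le4$. One should think of $(p_i,\lambda_i)$ as a bump of height $\lambda_i$ at $p_i$.

\begin{lemma}\label{pack}
Let $1\le d\le4$ and $0<\vartheta\le1$. Given countably many pairs $(p_i,\lambda_i)\in\Gamma\times(0,\infty)$, set
\[
F_r(z)=\sup\big\{\lambda_i:\ \lambda_i\le\vartheta r\text{ and }|z-p_i|\le3\sqrt{\lambda_ir}\big\},
\]
with $\sup\emptyset=0$. Then
\[
\sum_r\int_\Gamma\Big(r^{-d-1}\int_{B(x,r)}F_r\,d\sigma\Big)^2d\sigma(x)\lesssim\vartheta^{2-d/2}\sum_i\lambda_i^d .
\]
\end{lemma}

\begin{proof}
By monotone convergence we may assume that the family is finite. Set $B_i(r)=B(p_i,\sqrt{\lambda_ir})$. We define sets of indices $A_r$ by induction, starting with $A_r=\emptyset$ for small $r$. The candidates at scale $r$ are the elements of $A_{r/2}$ and the $i$ such that $\vartheta r/2<\lambda_i\le\vartheta r$. We go through them in order of decreasing $\lambda_i$, and put $i$ in $A_r$ when $B_i(r)$ misses the balls already selected. The scales $r$ such that $i\in A_r$ form an interval. When it is not empty, we denote its upper end by $T_i\le\infty$.

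If $\lambda_i\le\vartheta r$, there is $k\in A_r$ with $\lambda_k\ge\lambda_i$ and $|p_i-p_k|\le7\sqrt{\lambda_kr}$. This follows by induction on $r$, because $7/\sqrt2+2<7$. Thus $F_r\le\sum_{k\in A_r}\lambda_k\one_{11B_k(r)}$. Set $\rho_k=\lambda_k/r$ and $A(x,r)=\{k\in A_r:|p_k-x|<12r\}$. Then
\begin{equation}\label{p1}
r^{-d-1}\int_{B(x,r)}F_r\,d\sigma\lesssim\sum_{k\in A(x,r)}\rho_k^{1+d/2}.
\end{equation}
For $k\in A_r$ we have $\lambda_k\le r\le T_k$. So the weights $w_k(r)=(\lambda_k/r)^{1/4}+(r/T_k)^{1/4}$ satisfy $\sum_{r:\,k\in A_r}w_k(r)\lesssim1$. We claim that
\begin{equation}\label{p2}
\sum_{k\in A(x,r)}\rho_k^{d/2}/w_k(r)\lesssim1 .
\end{equation}
Pick $k_0\in A(x,r)$ with $T_{k_0}$ maximal. Its term is at most $1$. If $k\in A(x,r)\sm\{k_0\}$ and $r\le s\le T_k$, then both $k$ and $k_0$ lie in $A_s$, so $\sqrt{\lambda_ks}\le|p_k-p_{k_0}|\le24r$. In particular $T_k<\infty$. For a given $T\ge r$, the balls $B_k(T)$ with $k\in A(x,r)\sm\{k_0\}$ and $T_k=T$ are therefore disjoint and contained in $B(x,36r)$. By \eqref{AR}, the sum of $\rho_k^{d/2}$ over these $k$ is at most $C(r/T)^{d/2}$. They contribute at most $C(r/T)^{d/2-1/4}$ to \eqref{p2}, and the claim follows by summing over $T$.

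By Cauchy--Schwarz and \eqref{p2}, the square of \eqref{p1} is at most
\[
C\sum_{k\in A(x,r)}\rho_k^{2+d/2}w_k(r)\le C\vartheta^{2-d/2}\sum_{k\in A(x,r)}\rho_k^{d}\,w_k(r),
\]
since $\rho_k\le\vartheta$ and $d\le4$. We integrate in $x$, sum over $r$, and get the lemma.
\end{proof}

From now on $\Gamma$ is uniformly rectifiable. We call a function $e(x,r)$ \emph{Carleson} if it has a measurable majorant $\bar e$ such that $\sum_{r\le R}\int_{B(x_0,R)}\bar e(x,r)^2d\sigma(x)\lesssim R^d$ for all $x_0\in\Gamma$ and $R>0$. Set
\[
d_{x,r}(\sigma,\nu)=r^{-d-1}\sup_f\Big|\int f\,d(\sigma-\nu)\Big|,\qquad\tau(x,r)=\inf_\nu d_{x,r}(\sigma,\nu),
\]
where $f$ runs over the $1$-Lipschitz functions that vanish outside $B(x,r)$, and $\nu$ over the flat measures $c\H^d|_P$, with $P$ a $d$-plane. These are Tolsa's $\alpha$-numbers. They are bounded, $\tau(y,s)\lesssim\tau(x,2s)$ when $|x-y|\le s$, and $\tau$ is Carleson by \cite[Theorem 1.2]{To}. Then so is $\tau^*(x,r)=\sum_{i\ge0}2^{-i}\tau(x,2^ir)$, because $\tau(x,2^ir)$ is Carleson with constant $C(1+i)$.

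Choose $\nu_{x,r}=c_{x,r}\H^d|_{P_{x,r}}$ such that $d_{x,r}(\sigma,\nu_{x,r})\lesssim\tau(x,r)$, $c_{x,r}\approx1$, and $P_{x,r}$ meets $B(x,r/100)$. A minimizer has these properties when $\tau(x,r)$ is small; otherwise any plane through $x$ will do. For $x,y\in\Gamma$ with $|x-y|\le s$ and $Z\in\R^n$, we have the standard estimates
\begin{equation}\label{planes}
\begin{gathered}
|\dist(Z,P_{y,s})-\dist(Z,P_{x,2s})|\lesssim\tau(x,2s)\,(s+|Z-y|),\\
|c_{y,s}-c_{x,2s}|\lesssim\tau(x,2s)
\end{gathered}
\end{equation}
(see \cite[Section 3]{To}). They are obtained by testing $\nu_{y,s}-\nu_{x,2s}$ against $\chi\dist(\cdot,P_{x,2s})$ and then against $s\chi$, where $\chi$ is a bump function on $B(y,s)$. Telescoping \eqref{planes} towards large scales gives
\begin{equation}\label{up}
d_{x,2^kr}(\sigma,\nu_{x,r})\lesssim\sum_{0\le i\le k}\tau(x,2^ir).
\end{equation}
Telescoping towards small scales, with $Z=y$, gives
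\begin{equation}\label{down}
\dist(y,P_{x,r})\le C\sum_{s\le2r}s\,\tau(y,s)\quad\text{for }y\in\Gamma\cap B(x,r/2).
\end{equation}

\begin{lemma}\label{geom}
If $d\le4$, the following function is Carleson:
\[
e(x,r)=r^{-n-1}\int_{B(x,r/10)}|\delta(X)-\dist(X,P_{x,r})|\,dX .
\]
\end{lemma}

\begin{proof}
Write $P=P_{x,r}$ and $t=\dist(\cdot,P)$, and let $\pi$ be the orthogonal projection on $P$. We have $\delta(X)-t(X)\le\delta(\pi X)$. Testing against $\delta$ times a bump function gives $\int_{P\cap B(x,r/2)}\delta\,d\H^d\lesssim r^{d+1}\tau(x,r)$. So $(\delta-t)_+$ contributes at most $C\tau(x,r)$ to $e(x,r)$.

Now let $X\in B(x,r/10)$ satisfy $\delta(X)<t(X)$, and let $y\in\Gamma\cap B(x,r/5)$ be a nearest point to $X$. Then $t(X)-\delta(X)\le t(y)\le r/4$, and
\begin{equation}\label{pyth}
|\pi X-\pi y|^2\le\delta(X)^2-(t(X)-t(y))^2\le2t(X)t(y),
\end{equation}
which is at most $rt(y)$. For $z\in\Gamma$, set
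\[
F(z)=\sup\{t(y):\ y\in\Gamma\cap B(x,r/5),\ |y-z|^2\le r\,t(y)\}.
\]
This function vanishes outside $B(x,r)$. For $\lambda\in2^\Z$, take a maximal $\sqrt{\lambda r}$-separated subset of $E_\lambda=\{y\in\Gamma\cap B(x,r/5):\lambda\le t(y)<2\lambda\}$, with $N_\lambda$ points. Then $N_\lambda(\lambda r)^{d/2}\lesssim\sigma(\{F\ge\lambda\})$. By \eqref{pyth}, the points $X$ as above for which $y\in E_\lambda$ fill a volume at most $CN_\lambda(\lambda r)^{d/2}r^{n-d}$. We multiply by $2\lambda$, sum over $\lambda$, and obtain
\begin{equation}\label{eF}
e(x,r)\lesssim\tau(x,r)+r^{-d-1}\int_{B(x,r)}F\,d\sigma .
\end{equation}

To estimate $F(z)$, let $y\in E_\lambda$ with $|y-z|^2\le2\lambda r$, and split the right-hand side of \eqref{down} in three. The scales $s>\sqrt{2\lambda r}$ contribute at most $C\Phi_r(z)$, where $\Phi_r(z)=\sum_{s\le4r}s\tau(z,s)$. The scales $s<2^{-j_0}\lambda$ contribute at most $\lambda/4$, if the constant $j_0$ is large enough. So either $\lambda\lesssim\Phi_r(z)$, or the remaining scales contribute at least $\lambda/2$. In the second case there is $s=2^j\lambda$, with $j\ge-j_0$ and $s^2\le2\lambda r$, such that $s\tau(y,s)\gtrsim2^{-j/2}\lambda$. Fix once and for all a maximal $s$-separated subset $Z_s$ of $\Gamma$ for each $s$, and pick $p\in Z_s$ with $|p-y|\le s$. Then
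\[
\tau(p,2s)\ge c2^{-3j/2},\qquad|z-p|\le3\sqrt{\lambda r},\qquad\lambda\le\vartheta_jr,
\]
where $\vartheta_j=\min(1,2\cdot4^{-j})$.

Fix $x_0\in\Gamma$ and $R>0$. Let $I_j$ be the set of pairs $(p,\lambda)$, $\lambda\in 2^\Z$, such that $s=2^j\lambda\le R$, $p\in Z_s\cap B(x_0,3R)$, and $\tau(p,2s)\ge c2^{-3j/2}$. Let $F^j_r$ be the function that Lemma \ref{pack} associates to $I_j$ and $\vartheta_j$. We have shown that, for $x\in B(x_0,R)$ and $r\le R$,
\[
F\lesssim\Phi_r+\sum_{j\ge-j_0}F_r^j .
\]
The contribution of $\Phi_r$ to \eqref{eF} is at most $C\sum_{i\ge-2}2^{-i}\fint_{B(x,r)}\tau(z,2^{-i}r)\,d\sigma(z)$, which is Carleson by Cauchy--Schwarz and Fubini. Next, $\tau(\cdot,4s)\gtrsim2^{-3j/2}$ on $\Gamma\cap B(p,s/2)$ when $(p,\lambda)\in I_j$, and these balls are disjoint for a given $s$. Hence $\sum_{I_j}(2^j\lambda)^d\lesssim2^{3j}R^d$. The bound that Lemma \ref{pack} gives for $F^j_r$ is thus
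\[
C\vartheta_j^{2-d/2}\sum_{I_j}\lambda^d\lesssim2^{-(4-d)j}\,2^{(3-d)j}R^d=2^{-j}R^d .
\]
We sum over $j$ with Minkowski's inequality, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We apply Lemma \ref{crit} to $a=\delta^{d+1-n}$, with the divergence free field used in \cite{Fe}. Set
\[
J(X)=\kappa\int_\Gamma\frac{X-y}{|X-y|^n}\,d\sigma(y),\qquad R_\beta(X)=\kappa_\beta\int_\Gamma\frac{d\sigma(y)}{|X-y|^{d+\beta}},\qquad g=\frac{R_1^3}{R_2^2}.
\]
The constants are chosen so that, when $\sigma$ is replaced by $c\H^d|_P$ and $t=\dist(\cdot,P)$, we get $J=ct^{d+1-n}\nabla t$ and $R_\beta=ct^{-\beta}$, hence $g=ct$. By \eqref{AR}, $|J|\lesssim a$, $g\approx\delta$, and $|\nabla g|\lesssim1$. In particular $V=\nabla g-a^{-1}J$ is bounded.

Let $W(x,r)=\{X\in B(x,r/10):\delta(X)\ge r/200\}$ and $t=\dist(\cdot,P_{x,r})$. We claim that
\begin{equation}\label{Vest}
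|V|\lesssim\tau^*(x,r)+r^{-1}|\delta-t|\quad\text{on }W(x,r).
\end{equation}
We may assume that $\tau(x,r)$ is small. Then $P_{x,r}\cap B(x,r/2)$ lies within $r/400$ of $\Gamma$, so $t\approx r$ on $W(x,r)$. We now argue as in \cite{DEM}. Let $\mathcal K$ be smooth away from $0$ and homogeneous of degree $-d-\beta$, with $\beta\ge1$, and let $X\in W(x,r)$. On $\Gamma\cup P_{x,r}$, the function $\mathcal K(X-\cdot)$ is a sum over $k\ge0$ of functions supported in $B(x,2^kr)$, with Lipschitz constants $C(2^kr)^{-d-\beta-1}$. By \eqref{up},
\[
\Big|\int \mathcal K(X-y)\,d(\sigma-\nu_{x,r})(y)\Big|\lesssim r^{-\beta}\tau^*(x,r).
\]
This applies to $R_1$, $R_2$, their gradients, and $J$. It yields
\[
\nabla g=c_{x,r}\nabla t+O(\tau^*(x,r)),\qquad a^{-1}J=c_{x,r}(t/\delta)^{d+1-n}\nabla t+O(\tau^*(x,r)),
\]
and \eqref{Vest} follows.

If $r/100\le\delta(X)<r/50$ and $x\in\Gamma\cap B(X,2\delta(X))$, then $B_X\subset W(x,r)$, and so $V^\flat(X)\lesssim\tau^*(x,r)+e(x,r)$. We square, average over these $x$, and integrate in $X$. Lemma \ref{geom} then gives $V\in CM_1$, as needed.
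\end{proof}

\subsection{Singularity when $d\ge5$}

We turn to Theorem \ref{T2}. As in the classical examples of singular elliptic measures \cite{CFK}, \cite{MM}, small oscillations will accumulate over many scales. Here they have to be produced by the geometry alone.

Set $m=n-d\ge2$ and $Q_0=[0,1)^d$. For a Lipschitz map $f:\R^d\to\R^m$, let $\nu_f$ be the projection on $\R^d$ of the measure $\omega^\infty$ for $L_\infty$ and the graph of $f$, normalized by $\nu_f(Q_0)=1$. It is doubling on $\R^d$, so it does not charge the boundaries of cubes. By Lemma \ref{stab}, if $f_k\to f$ locally uniformly, with bounded Lipschitz constants, then
\begin{equation}\label{conv}
\int_Q\phi\,d\nu_{f_k}\to\int_Q\phi\,d\nu_f\quad\text{for all cubes $Q$ and continuous $\phi$.}
\end{equation}

Fix $K\ge1$ and $0<\eta<1/2$; the constants below may depend on both. Fix a unit vector $e\in\R^m$ and $b\in C_c^\infty(B(0,1))$ with $0\le b\le b(0)=1$ and $|\nabla b|\le2$. For small $h>0$, set $w=2h/\eta$, $S=[3/8,5/8]^d$, $Z=(S\cap\sqrt h\,\Z^d)+\Z^d$, and
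\[
\psi(x)=h\sum_{p\in Z}b\Big(\frac{x-p}{w}\Big)e,\qquad\phi(x)=-\cos(2\pi x_1).
\]
The bumps are disjoint, so $|\psi|\le h$ and $|\nabla\psi|\le\eta$. There are $O(h^{-d/2})$ of them in $Q_0$, and they can be covered by finitely many dyadic cubes of total measure $O(h^{d/2})$. Their effect on harmonic measure is much larger than this.

\begin{lemma}\label{model}
If $h$ is small and $M:\R^d\to\R^m$ is linear, with $\|M\|\le K$, then $\int_{Q_0}\phi\,d\nu_{M+\psi}\ge ch$.
\end{lemma}

\begin{proof}
Let $P$ and $\Gamma$ be the graphs of $M$ and $M+\psi$. The map
\[
\Psi(x,y)=\big(x,\ y+(1-|y-Mx|/w)_+\,\psi(x)\big)
\]
is bilipschitz on $\R^n$, uniformly in $h$, and sends $P$ to $\Gamma$. It commutes with the translations in $\Lambda=\{(k,Mk):k\in\Z^d\}$. It is the identity outside the $Ch$-neighborhood of $Z'=\{(p,Mp):p\in Z\}$. Write $X=z+t$, with $z\in P$ and $t\in P^\perp$. The pullback of $L_\infty$ by $\Psi$ has the form $-\dv|t|^{1-m}(I+E)\nabla$, where $I+E$ is symmetric, bounded, uniformly elliptic, and $\Lambda$-periodic. We work on $\R^n/\Lambda$, with the measure $d\rho=|t|^{1-m}dz\,dt$.

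We first estimate $E$. Let $N=\{X:\dist(z,Z')\le C_1h\}$, with $C_1$ large. If $X\notin N$, then $z\in\Gamma$, so $\delta(X)\le|t|$, and $E$ is the scalar $(|t|/\delta)^{m-1}-1\ge0$. If in addition $E\neq0$, a nearest point to $X$ lies on a bump, and \eqref{pyth} applies. Thus $E$ is supported where
\begin{equation}\label{supp}
\dist(z,Z')\le C\sqrt{h(h+|t|)}.
\end{equation}
For a given $t$, these $z$ have measure at most $C\min(1,(h+|t|)^{d/2})$ in $P/\Lambda$. Also $|E|\lesssim h/(h+|t|)$, because $E$ is bounded and $|\delta-|t||\le h$. Therefore
\begin{equation}\label{E2}
\int|E|^2d\rho\lesssim h^2\int_0^\infty r^{-2}\min(1,r^{d/2})\,dr\lesssim h^2 .
\end{equation}

Next we find the Green function. For $T\le\infty$, let $W_T$ be the completion, for the norm $\|\nabla v\|_{L^2(\rho)}$, of the Lipschitz functions on $\R^n/\Lambda$ with compact support in $\{0<|t|<T\}$. This is a space of functions, by Hardy's inequality in the variable $|t|$. By Lax--Milgram and \eqref{E2}, there is $v_T\in W_T$, of norm $O(h)$, such that
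\[
\int(I+E)\nabla v_T\cdot\nabla\zeta\,d\rho=-\int E\nabla|t|\cdot\nabla\zeta\,d\rho\quad\text{for }\zeta\in W_T.
\]
Since $\dv(|t|^{1-m}\nabla|t|)=0$, the function $|t|+v_T$ is a solution in $\{0<|t|<T\}$. For $T<\infty$ it is nonnegative, by the maximum principle. Let $v\in W_\infty$ be a weak limit of the $v_T$ as $T\to\infty$. Then $G=|t|+v$ is a nonnegative solution with zero trace and locally finite energy. It is not zero, because $|t|$ has infinite energy. So $G\circ\Psi^{-1}$ is the Green function with pole at infinity. Let $\nu$ be the corresponding multiple of $\nu_{M+\psi}$. By \eqref{riesz} and a partition of unity,
\[
\int_{Q_0}U(x,Mx)\,d\nu(x)=-\int(I+E)\nabla G\cdot\nabla U\,d\rho
\]
for every periodic Lipschitz $U$ that decays exponentially in $|t|$, together with its gradient. The choice $U=e^{-|t|}$ shows that $\nu(Q_0)\lesssim1$.

Now view $\phi$ as a function on $P$. It has the form $-\cos(\xi\cdot z)$, with $\xi\in P$ and $|\xi|\approx1$. Take $U=\phi(z)e^{-|\xi||t|}$. Then $\dv(|t|^{1-m}\nabla U)=0$, so $\int\nabla v\cdot\nabla U\,d\rho=0$. Also $\int\nabla|t|\cdot\nabla U\,d\rho=0$, because $\phi$ has mean zero. By \eqref{E2}, $\int E\nabla v\cdot\nabla U\,d\rho=O(h^2)$. Finally, $\int_N|\nabla U|\,d\rho\lesssim h^{d/2}\le h^2$. Altogether,
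\[
\int_{Q_0}\phi\,d\nu=|\xi|\int_{N^c}E\,\phi(z)\,e^{-|\xi||t|}\,d\rho+O(h^2).
\]
Since $\phi\ge1/\sqrt2$ on $Z'$, \eqref{supp} shows that the integrand is nonnegative for $|t|\le c/h$. The region $|t|>c/h$ contributes $O(h^2)$.

It remains to find a set of measure $\gtrsim1$ where the integrand is $\gtrsim h$. Let $u$ be the projection of $(0,e)$ on $P^\perp$, so that $|u|\approx1$. If $z=(x,Mx)$ with $x\in S$, there is $p\in Z$ with $|p-x|\lesssim\sqrt h$. The point $(p,Mp+he)$ lies on $\Gamma$, so
\[
\delta(X)^2\le Ch+|t-hu|^2\le|t|^2-2h\,t\cdot u+C_2h .
\]
Hence $E\gtrsim h$ on the set where $X\notin N$, $x\in S$, $t\cdot u\ge C_2$, and $|t|\le2C_2/|u|$. This set has measure $\gtrsim1$, and $\phi(z)e^{-|\xi||t|}\gtrsim1$ on it.
\end{proof}

We measure singularity with the Hellinger affinity. Let $k_f$ be the density of the absolutely continuous part of $\nu_f$, and set $\cA(f,E)=\int_E\sqrt{k_f}\,dx$. Then $\cA(f,E)\le\sqrt{\nu_f(E)|E|}$. If $E$ is a finite union of dyadic cubes,
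\begin{equation}\label{inf}
\cA(f,E)=\inf\sum_R\sqrt{\nu_f(R)|R|},
\end{equation}
where the infimum is over the finite partitions of $E$ into dyadic cubes $R$. Indeed, the square roots of the dyadic averages of $\nu_f$ tend to $\sqrt{k_f}$ almost everywhere and are bounded in $L^2(E)$. We shall also use that, for a dyadic cube $Q$ of side $\ell$ and $0<\kappa\le1$,
\begin{equation}\label{gain}
\int_Q\phi(x/\ell)\,d\nu_f\ge\kappa\,\nu_f(Q)\quad\Longrightarrow\quad\cA(f,Q)^2\le\Big(1-\frac{\kappa^2}8\Big)\nu_f(Q)|Q|.
\end{equation}
To see this, set $\zeta=1-\frac\kappa4\phi(\cdot/\ell)$. Then $\cA(f,Q)^2\le\int_Q\zeta\,d\nu_f\int_Q\zeta^{-1}dx$. The first factor is at most $(1-\kappa^2/4)\nu_f(Q)$. The second is at most $(1+\kappa^2/8)|Q|$, since $(1-s)^{-1}\le1+s+2s^2$ for $|s|\le1/2$.

\begin{lemma}\label{step}
Let $g\in C^1_0$, and let $E\subset Q_0$ be a finite union of dyadic cubes on which $\|\nabla g\|\le K$. For small dyadic $\ell$, set $g_\ell=g+\ell\psi(\cdot/\ell)\one_E\in C_0^1$. Then
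\[
\limsup_{\ell\to0}\cA(g_\ell,E)\le(1-c'h^2)\,\cA(g,E).
\]
\end{lemma}

\begin{proof}
Call a dyadic cube $Q=q+\ell Q_0$ interior if $\dist(Q,\R^d\sm E)\ge\sqrt\ell$. We claim that for $\ell$ small, $\int_Q\phi(x/\ell)\,d\nu_{g_\ell}\ge\frac12ch\,\nu_{g_\ell}(Q)$ for every interior cube. Otherwise, take a sequence of counterexamples with $\ell\to0$ and $\nabla g(q)\to M$. The maps $x\mapsto\ell^{-1}(g_\ell(q+\ell x)-g(q))$ have bounded Lipschitz constants and converge locally uniformly to $M+\psi$. The equation $L_\infty u=0$ is invariant under translations and dilations, so \eqref{conv} contradicts Lemma \ref{model}.

The other cubes of side $\ell$ in $E$ have total measure $o(1)$. Fix a partition of $E$ as in \eqref{inf}. By \eqref{gain} and Cauchy--Schwarz in each $R$,
\[
\cA(g_\ell,E)\le(1-c'h^2)\sum_R\sqrt{\nu_{g_\ell}(R)|R|}+o(1).
\]
Now $\nu_{g_\ell}(R)\to\nu_g(R)$ by \eqref{conv}, and we conclude with \eqref{inf}.
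\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{conv} and \eqref{inf}, the set $\{f\in C^1_0:\cA(f,Q_0)<\varepsilon\}$ is open. Let us check that it is dense. Given $f$ and $\eta$, take $K\ge\|\nabla f\|_\infty$, let $h$ be small, and set $N=\lceil h^{-9/4}\rceil$. Start from $f_0=f$ and $E_0=Q_0$. Given $f_k$, equal to $f$ on $E_k$, apply Lemma \ref{step} to get $f_{k+1}=(f_k)_\ell$ such that
\[
\cA(f_{k+1},E_k)\le(1-c'h^2)\cA(f_k,E_k)+h/N.
\]
Then define $E_{k+1}$ by removing from $E_k$ finitely many dyadic cubes that cover the new bumps, of total measure at most $Ch^{d/2}$. All the bumps are disjoint, so $|f_N-f|\le h$ and $|\nabla(f_N-f)|\le\eta$. Splitting $Q_0$ into $E_N$ and $Q_0\sm E_N$, we get
\[
\cA(f_N,Q_0)\le(1-c'h^2)^N+h+(CNh^{d/2})^{1/2}.
\]
This tends to $0$ with $h$, because $2<9/4<d/2$. Density follows.

By Baire's theorem and translation invariance, for $f$ in a dense $G_\delta$ set we have $k_f=0$ almost everywhere on each unit dyadic cube. Then $\omega^\infty$ is singular, and so is each $\omega^X$.
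\end{proof}

\subsection{Failure of the converse}

We finish with Theorem \ref{T3}. Write $d=j+s$, where $j\ge0$ is an integer and $0<s\le1$, and set $q=n-j$. Then $s<q-1$, so $q\ge2$, and $q\ge3$ if $s=1$. We shall take $\Gamma=\R^j\times K$, where $K\subset\R^q$ is an unbounded Cantor set of dimension $s$.

\ms\noindent\emph{A family of Cantor sets.}
Let $\Sigma$ be the set of sequences $w\in\{\pm1\}^\Z$ such that $w_k=1$ for all sufficiently negative $k$, and let $o$ be the constant sequence $1$. A node of level $k$ is a truncated sequence $v=w|k=(w_i)_{i<k}$. It has two children $v^\pm$, and defines a cylinder $[v]=\{w:w|k=v\}$. We give $\Sigma$ the measure for which the cylinders of level $k$ have mass $2^{-k}$.

If $s<1$, let all the $S_k$, $k\in\Z$, be the unit circle of $\R^2\subset\R^q$. If $s=1$, let $S_k$ run cyclically through the unit circles of the three coordinate planes of $\R^3\subset\R^q$. A configuration $\theta$ assigns a vector $\theta_v\in S_k$ to each node $v$ of level $k$. Set $\lambda=2^{-1/s}$ and
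\[
x_\theta(w)=\sum_{k\in\Z}\lambda^k\big(w_k\theta_{w|k}-\theta_{o|k}\big).
\]
The terms vanish for very negative $k$. If $w$ and $w'$ first differ at the index $k$, then
\begin{equation}\label{bilip}
c\lambda^k\le|x_\theta(w)-x_\theta(w')|\le4\lambda^k,
\end{equation}
where $c$ depends only on $s$. For the lower bound, take the scalar product with $u=\theta_{w|k}$. Its absolute value is at least
\[
2\lambda^k\Big(1-\sum_{i\ge1}\lambda^i\max_{u'\in S_{k+i}}|u\cdot u'|\Big).
\]
This is enough when $s<1$, because $\lambda<1/2$. When $s=1$ we have $\lambda=1/2$, but some coordinate of $u$ has size at least $1/\sqrt3$. So one of the first three maxima is at most $\sqrt{2/3}$, which is again enough.

By \eqref{bilip}, $K_\theta=x_\theta(\Sigma)$ is closed, and the image $\mu_\theta$ of the measure on $\Sigma$ is Ahlfors regular of dimension $s$, uniformly in $\theta$. Let $\omega_\theta$ be the harmonic measure with pole at infinity for $L_{\alpha,\mu_\theta}$ on $\R^q\sm K_\theta$, and write $\omega_\theta(v)=\omega_\theta(x_\theta([v]))>0$.

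The ratios $\omega_\theta(v)/\omega_\theta(v')$ are continuous in $\theta$, for the product topology. Indeed, when $\theta$ converges, $x_\theta$ converges uniformly on each cylinder. By \eqref{bilip} and $x_\theta(o)=0$, the distance functions then converge locally uniformly, and so do the $D_{\alpha,\mu_\theta}$ away from the limit set. Thus Lemma \ref{stab} applies. Since $x_\theta([v])$ stays at a definite distance from the rest of $K_\theta$, the weak convergence implies the convergence of its mass.

\ms\noindent\emph{Choice of the angles.}
We use the following principle, which is behind Gromov's waist theorem \cite{Gr}, \cite{Me}; see \cite[Theorem 2.1]{Kl} for this formulation.

\smallskip
\emph{Let a finite group act smoothly and freely on a closed connected manifold $\mathcal T$ of dimension $p$, and by linear isometries on $\R^p$. Suppose that some smooth equivariant map $\mathcal T\to\R^p$ has $0$ as a regular value and vanishes on exactly one orbit. Then every continuous equivariant map $\mathcal T\to\R^p$ has a zero.}
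\smallskip

Fix vectors $u_k\in S_k$ and an integer $N\ge1$. Let $v_N=o|(-N)$, and let $\mathcal V$ consist of $v_N$ and its descendants of levels less than $N$. Let $\mathcal T$ be the set of configurations such that $\theta_v=u_k$ for each node $v\notin\mathcal V$, where $k$ is the level of $v$. This is a torus of dimension $p=\#\mathcal V$.

Given signs $\epsilon_v=\pm1$ for $v\in\mathcal V$, set $\epsilon_v=1$ for the other nodes, and define $\gamma:\Sigma\to\Sigma$ by $\gamma(w)_k=\epsilon_{w|k}w_k$. These $2^p$ maps form a group, the automorphism group of a finite binary tree. They preserve the measure on $\Sigma$, permute the nodes of each level, preserve $\mathcal V$, and fix $v_N$. The group acts on $\mathcal T$ and on $\R^{\mathcal V}$ by
\[
(\gamma\theta)_{\gamma v}=\epsilon_v\theta_v,\qquad(\gamma y)_{\gamma v}=\epsilon_vy_v .
\]
The action on $\mathcal T$ is free: if $v$ has minimal level among the nodes with $\epsilon_v=-1$, then $\gamma v=v$ and $(\gamma\theta)_v=-\theta_v$. The map $\theta\mapsto(\theta_v\cdot u_{{\rm level}(v)})_{v\in\mathcal V}$ is equivariant and has $0$ as a regular value. It has $2^p$ zeros, which therefore form one orbit.

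Now consider the continuous map $F:\mathcal T\to\R^{\mathcal V}$ given by
\[
F_v(\theta)=\frac{\omega_\theta(v^+)-\omega_\theta(v^-)}{\omega_\theta(v_N)}.
\]
By construction, $\gamma(w)_k(\gamma\theta)_{\gamma(w)|k}=w_k\theta_{w|k}$ for all $w$ and $k$. So $x_{\gamma\theta}\circ\gamma-x_\theta$ is constant. The set, the measure, and hence the operator and its harmonic measure are merely translated when we replace $\theta$ by $\gamma\theta$, while the piece labelled $v$ receives the label $\gamma v$. Since $\gamma(v^\pm)=(\gamma v)^{\pm\epsilon_v}$, we get $F_{\gamma v}(\gamma\theta)=\epsilon_vF_v(\theta)$. Thus $F$ is equivariant, and it vanishes at some configuration $\theta^N$.

Let $\theta$ be the limit of a subsequence of the $\theta^N$. Each node lies in $\mathcal V$ for $N$ large, so by continuity $\omega_\theta(v^+)=\omega_\theta(v^-)$ for every $v$. Any two nodes have a common ancestor, and hence $\omega_\theta$ is a multiple of $\mu_\theta$.

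\begin{proof}[Proof of Theorem \ref{T3}]
Take $\Gamma=\R^j\times K_\theta$ and $\mu=\H^j\times\mu_\theta$. Write $X=(X',X'')\in\R^j\times\R^q$. By integration over $\R^j$, $D_{\alpha,\mu}(X)$ is a constant multiple of $D_{\alpha,\mu_\theta}(X'')$. Also $d+1-n=s+1-q$. So the Green function $G$ of $K_\theta$, viewed as a function of $X$, is the Green function of $\Gamma$. By \eqref{riesz} and Fubini, $\omega^\infty$ is a multiple of $\mu$. This is (i). By \eqref{cfms} and Harnack's inequality we also get $G\approx\delta$, and then $|\nabla G|\lesssim1$.

For $\alpha=\infty$, (ii) follows from (i) and \eqref{cfms}. For $\alpha<\infty$, we check that a change of measure is a scalar Carleson perturbation, in the spirit of \cite{FP}. Write $\mu'=f\mu$, with $f\approx1$, and let $a$ and $a'$ be the coefficients of $L_{\alpha,\mu}$ and $L_{\alpha,\mu'}$. Then $a'=ba$, where $b=H^{(n-1-d)/\alpha}$ and
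\[
H(X)=\int_\Gamma k_X(y)f(y)\,d\mu(y)\approx1,\qquad k_X(y)=\frac{D_{\alpha,\mu}(X)^\alpha}{|X-y|^{d+\alpha}}.
\]
Since $\int k_X\,d\mu=1$, the kernel $\psi_X=\delta(X)\nabla_Xk_X$ satisfies
\[
\int\psi_X\,d\mu=0,\qquad|\psi_X(y)|+|X-y||\nabla_y\psi_X(y)|\lesssim\frac{\delta(X)^\alpha}{|X-y|^{d+\alpha}}
\]
for $|X-y|\ge\delta(X)/2$. For such kernels, the $T(1)$ theorem for square functions on Ahlfors regular sets \cite[Theorem 3.2]{HMMM} gives
\[
\int_\Omega\Big|\int\psi_X\varphi\,d\mu\Big|^2\delta(X)^{d-n}dX\lesssim\|\varphi\|_{L^2(\mu)}^2 .
\]
Given a ball $B$ centered on $\Gamma$, we apply this to $f\one_{2B}$ and use the size bound for the rest of $f$. We get $\delta\nabla H\in CM$. Now apply Lemma \ref{crit} to $a'$, with $g=G/b$ and $J=a\nabla G$. Then $V=-b^{-2}G\nabla b\in CM$, and (ii) follows.

Finally, let $d$ be an integer, so that $j=d-1$. Let $\varphi=(\varphi',\varphi''):\R^d\to\R^{d-1}\times\R^q$ be Lipschitz, and set $E=\varphi^{-1}(\Gamma)$. By \eqref{bilip}, a finite chain in $K_\theta$ with steps at most $r$ has diameter at most $Cr$. So, on any line, the derivative of $\varphi''$ vanishes at each density point of $E$ where it exists. By Fubini, $\nabla\varphi''=0$ almost everywhere on $E$. Then $\nabla\varphi$ has rank at most $d-1$ almost everywhere on $E$, and $\H^d(\varphi(E))=0$ by the area formula. Thus $\Gamma$ is purely unrectifiable.
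\end{proof}

\end{document}
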